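\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{mainThm}{Theorem}
\renewcommand{\themainThm}{\Roman{mainThm}}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Rem}[subsubsection]{Remark}
\newtheorem{Question}[subsubsection]{Question}
\numberwithin{equation}{subsection}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
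\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tor}{\mathrm{tor}}

\title{Effective density of Hecke orbits in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove a quantitative form of the Chai--Oort Hecke orbit conjecture for Siegel modular varieties. On every central leaf, the proportion of the $\ell$-power Hecke neighbours of a point that lie on a proper subvariety decays like a power of the level. The bound is uniform in the point and linear in the degree of the subvariety. We also prove a bound that is uniform in the leaf and in $p$: a subvariety of degree $e$ of the moduli space contains asymptotically at most a proportion $O(e/p)$ of any Hecke orbit, supersingular orbits included. The Hasse invariant shows that this is optimal. The proof combines the Hecke orbit theorem with property (T), applied to a Hilbert space of algebraic cycles, and with an algebraic form of Demailly's self-intersection inequality. A second ingredient is that a Hecke-stable subvariety of codimension $c$ has degree at least a constant times $p^c$.
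\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The quantitative Hecke orbit problem}
Fix $g\ge 2$ and $n\ge 3$, and let $p\nmid n$ be a prime. Let $\A$ be the moduli space over $\fpbar$ of principally polarised abelian varieties of dimension $g$ with symplectic level $n$ structure. It has dimension $D=g(g+1)/2$. A \emph{central leaf} of $\A$ is the locus where the polarised $p$-divisible group has a given isomorphism class. Leaves are smooth and locally closed \cite{Oort04}.

The Hecke orbit conjecture says that every prime-to-$p$ Hecke orbit is Zariski dense in its leaf. It was proved by Chai for ordinary points \cite{Chai95}, by Chai--Oort for $\A$, and by D'Addezio--van Hoften for Shimura varieties of Hodge type \cite{DvH}.

Over $\mathbb{C}$ much more than density is known: Hecke neighbours equidistribute, with an error that is a negative power of the level \cite{COU}. In characteristic $p$ there is no invariant measure to integrate against, but the following question still makes sense.

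\begin{Question}\label{Q:main}
Let $Z$ be a proper closed subset of a leaf $C$, and let $x\in C$. How many Hecke neighbours of $x$ of a given level can lie on $Z$? How does the answer depend on $x$, $Z$ and $p$?
\end{Question}

The density theorem says that some neighbour of some level lies outside $Z$. The closest further work we know is that of Lam--Shankar \cite{LS}. They prove an algebraic analogue of Hecke equidistribution, and the Andr\'e--Pink--Zannier conjecture for ordinary function field points with big monodromy. These are Zariski density statements. Asymptotic estimates are available for the intersections of curves with special divisors on orthogonal Shimura varieties \cite{MST,JSY}. To our knowledge, no rate was known in Question \ref{Q:main} for general $Z$ in a leaf of dimension at least two.

\subsection{Main results}\label{Sec:Results}
Let $\omega$ be the Hodge line bundle. Fix a power $L$ of $\omega$ that embeds the minimal compactification over $\Z[1/n,\zeta_n]$ in a projective space $\PP^M$. The \emph{degree} of a locally closed subset of $\A$ is the sum of the degrees of the closures of its irreducible components. Both $M$ and $\deg\A$ are independent of $p$.

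Let $a\in\Sp_{2g}(\mathbb{A}_f^{np})$. For each prime $\ell\nmid np$, the $\Sp_{2g}(\Z_\ell)$-double coset of $a_\ell$ contains a unique element
\begin{equation}\label{Eq:Cartan}
\operatorname{diag}(\ell^{r_1},\dots,\ell^{r_g},\ell^{-r_1},\dots,\ell^{-r_g}),\qquad r_1\ge\dots\ge r_g\ge 0 .
\end{equation}
The \emph{level} of $a$ is $N=N(a)=\prod_\ell\ell^{r_1+\dots+r_g}$. We write $P=P(a)$ for its largest prime factor, with $P=1$ if $N=1$. For $x\in\A(\fpbar)$, let $T_a(x)$ be the multiset of Hecke neighbours of $x$ of type $a$. For example, if $a=\operatorname{diag}(m,\dots,m,m^{-1},\dots,m^{-1})$, then $N=m^g$ and $T_a(x)$ consists of the quotients of $A_x$ by the Lagrangian subgroups of $A_x[m^2]$ isomorphic to $(\Z/m^2)^g$. For $d\ge1$ put
\[
\delta_d=\frac{4}{d^2+d+2}.
\]

\begin{mainThm}\label{Thm:I}
Let $C\subseteq\A$ be a central leaf of dimension $d\ge1$ and let $Z\subsetneq C$ be closed. For all $x\in C(\fpbar)$, all $a$ and all $\varepsilon>0$,
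\[
\frac{\#(T_a(x)\cap Z)}{\#T_a(x)}\ \ll_{g,n,\varepsilon}\ (\deg C)^4\,\deg Z\cdot N^{\varepsilon}\Big(\frac{P^{gd}}{N}\Big)^{\delta_d}.
\]
\end{mainThm}

If $N$ is a power of a fixed prime $\ell$, the right side is $O(\deg Z\cdot N^{\varepsilon-\delta_d})$. For the ordinary locus the bound does not depend on $p$. The second theorem removes the dependence on the leaf altogether. It also covers supersingular points, whose orbits are finite.

\begin{mainThm}\label{Thm:II}
Let $Z\subsetneq\A$ be closed. For all $x\in\A(\fpbar)$, all $a$ and all $\varepsilon>0$,
\[
\frac{\#(T_a(x)\cap Z)}{\#T_a(x)}\ \ll_{g,n,\varepsilon}\ \deg Z\cdot\bigg(\frac1p+N^{\varepsilon}\Big(\frac{P^{gD}}{N}\Big)^{\delta_D}\bigg).
\]
\end{mainThm}

The term $1/p$ is optimal, since the non-ordinary locus is a union of Hecke orbits and has degree $O(p)$. In particular, up to a constant, the Hasse invariant has the smallest weight of any non-zero Siegel modular form that vanishes on a Hecke orbit.

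Both theorems follow from a bound for average orders of vanishing (Theorem \ref{Thm:Orders}). We deduce a Sturm bound at a single point, a bound for the proportion of Jacobians in every supersingular orbit, and a polynomial estimate of Andr\'e--Pink--Zannier type on every leaf (Section \ref{Sec:Consequences}). We also treat a class of proper Shimura varieties of Hodge type (Theorem \ref{Thm:Hodge}).

\begin{Rem}
One cannot save more than a power of $N$. Indeed $\#T_a(x)\ll N^{2g+\varepsilon}$, and by linear algebra $T_a(x)$ lies on a hypersurface of degree $O(\#T_a(x)^{1/d})$ that does not contain $C$.
\end{Rem}

\begin{Rem}
Our results use the Hecke orbit theorem as an input and do not reprove it. They also fall short of a complete answer to Question \ref{Q:main}. The method needs the Hecke operator to factor into $d$ operators of large level, so it gives nothing for a single large prime level. We do not expect $\delta_d$ to be the best exponent.
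\end{Rem}

\subsection{Degrees of Hecke-stable subvarieties}
The term $1/p$ in Theorem \ref{Thm:II} comes from the following result. It applies to the closures of all Newton strata, Ekedahl--Oort strata and central leaves.

\begin{mainThm}\label{Thm:III}
Let $W\subseteq\A$ be a non-empty closed subset of pure codimension $c$ that is stable under the Hecke correspondences from $\Sp_{2g}(\Q_\ell)$ for one prime $\ell\nmid np$. Then $\deg W\gg_{g,n}p^c$.
\end{mainThm}

The exponent is attained for $c=1$ by the non-ordinary locus and for $c=D$ by the superspecial locus.

\subsection{An overview of the proofs}
Choose a form $f$ of degree $e\le\deg Z$ that vanishes on $Z$ but not on $C$, and put $\nu=\ord(f)/e$. We need to bound the Hecke average of $\nu$ at a closed point. We regard $\nu$ as a function on all points of the scheme $C$, and we make it small one codimension at a time.

Suppose that $\nu\le\eta$ in codimension $c-1$. Then the excess $\max(\nu-\eta,0)$ in codimension $c$ has bounded $L^c$-norm, where each point is weighted by the degree of its closure. The bound does not depend on $e$. This is an algebraic form of Demailly's inequality for Lelong numbers \cite{Demailly}, and we prove it by differentiating as in Faltings' product theorem \cite{Faltings}.

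The same weights make the points of codimension $c$ in the Hecke tower into a measure space on which the Hecke group acts. An invariant $L^2$-function would give a Hecke-stable subvariety of codimension $c$, and on a leaf there is none. Property (T), in the explicit form due to Oh \cite{Oh}, therefore shows that a Hecke operator of large level makes the excess small. A Hecke average of $\nu$ is again the normalised order function of a form, so we can repeat the argument. After $d$ steps we reach closed points.

Oh's bound is the tool used over $\mathbb{C}$ in \cite{COU}, where it is applied to automorphic forms. Proving equidistribution through the decay of Lelong numbers is an idea from complex dynamics \cite{FJ,DS}.

On the whole of $\A$ there are invariant functions, and Theorem \ref{Thm:III} bounds their contribution. To prove that theorem we pull $W$ back to the flag space of Ekedahl--van der Geer \cite{EvdG}, which has dimension $g^2$. We cut it down to a finite Hecke-stable set by $g^2-c$ sections of degree $O(p)$. The mass formula shows that such a set has $\gg p^{g^2}$ points.

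\subsection{Structure of the article}
Section \ref{Sec:Prelim} fixes notation and states the main results we import. We prove the self-intersection inequality in Section \ref{Sec:Inequality} and carry out the induction on codimension in Section \ref{Sec:Cycles}. Theorem \ref{Thm:III} is proved in Section \ref{Sec:Degrees}. Section \ref{Sec:Proofs} contains the proofs of Theorems \ref{Thm:I} and \ref{Thm:II}, their consequences and some questions.

\section{Preliminaries}\label{Sec:Prelim}
All varieties are over $\fpbar$ unless we say otherwise. We write $t_+=\max(t,0)$.

\subsection{Degrees and orders of vanishing}\label{Sec:Orders}
We use the following standard facts.
\begin{itemize}
\item[(D1)] If $X\subseteq\PP^M$ is closed, reduced and equidimensional of degree $\Delta$, then the forms of degree $\Delta$ that vanish on $X$ have common zero set $X$. They generate the ideal of $X$ at each smooth point. This is the cone construction in the proof of \cite[Theorem 1]{Mumford}.
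\item[(D2)] If $X$ as above has dimension $d$ and is cut by hypersurfaces of degrees $e_1,\dots,e_d$, then the intersection multiplicities at the isolated points have sum at most $\Delta e_1\cdots e_d$. At a smooth point of $X$, the multiplicity is at least the product of the orders of vanishing of the $d$ equations \cite[\S\S12.2--12.4]{Fulton}.
\item[(D3)] For closed subsets $X,Y\subseteq\PP^M$ we have $\deg(X\cap Y)\le\deg X\cdot\deg Y$ \cite[Example 12.3.1]{Fulton}.
\end{itemize}

Let $V\subseteq\PP^M$ be smooth, locally closed and of pure dimension $d\ge1$. Write $V^{(c)}$ for its set of points of codimension $c$. For $\xi\in V^{(c)}$, let $\deg\xi\ge1$ be the degree of the closure of $\xi$.

Let $f$ be a section of $\mathcal{O}(e)$ on the closure of $V$, with $e\ge1$, that vanishes on no component of $V$. For a closed point $z\in V$, let $\ord_zf$ be the order of vanishing of $f|_V$ at $z$. For any $\xi\in V$, let $\ord_\xi f$ be the minimum of $\ord_zf$ over the closed points $z$ of $\overline{\{\xi\}}\cap V$. It is attained on a dense open subset. We put
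\[
\nu_f(\xi)=\frac{\ord_\xi f}{e}.
\]
Replacing $f$ by a power does not change $\nu_f$, so we may always assume that $f$ is a homogeneous polynomial. Applying (D2) to $f$ and $d-1$ general hyperplanes through a point gives
\begin{equation}\label{Eq:Trivial}
0\le\nu_f\le\deg V .
\end{equation}

\subsection{Hecke towers}\label{Sec:Towers}
Let $G$ be a unimodular locally profinite group and let $K\subseteq G$ be a compact open subgroup.

\begin{Def}
A \emph{Hecke tower} is a scheme $\widetilde S=\varprojlim S_{K'}$ with a right action of $G$, where $K'$ runs over the open subgroups of $K$, subject to the following conditions.
\begin{enumerate}
\item Each $S_{K'}$ is smooth and equidimensional, and $\widetilde S\to S_{K'}$ is a pro-\'etale $K'$-torsor.
\item Each $S_{K'}$ is dense and open in a given normal projective scheme $S_{K'}^*$ with an ample line bundle $L$. The transition maps and the isomorphisms $a\colon S_{K'}\to S_{a^{-1}K'a}$ extend to finite morphisms that pull $L$ back to $L$.
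\item The bundle $L$ embeds $S^*=S_K^*$ in a projective space $\PP^M$.
\end{enumerate}
\end{Def}

Put $S=S_K$. A subset of $S$ is \emph{stable} under a subgroup of $G$ if its preimage in $\widetilde S$ is. It is \emph{Hecke-stable} if it is $G$-stable. The \emph{Hecke orbit} of a point $\xi\in S$ is the image of $\tilde\xi G$, for any lift $\tilde\xi$. Closures of stable subsets are stable, because $\widetilde S\to S$ is open.

For $a\in G$ put $\deg a=\#(KaK/K)$. For a function $\phi$ on a Hecke-stable subset of $S$, define
\[
(T_a\phi)(\xi)=\frac1{\deg a}\sum_{hK\subseteq KaK}\phi(\tilde\xi h).
\]
This is the averaging operator of the finite \'etale correspondence $\pi_1,\pi_2\colon S_{K\cap aKa^{-1}}\to S$. The left side in Theorems \ref{Thm:I} and \ref{Thm:II} is $(T_a1_Z)(x)$.

From now on, $V\subseteq S$ denotes a smooth, locally closed, Hecke-stable subscheme of pure dimension $d\ge1$. An \emph{order function} on $V$ is a function $\nu_f$, where $f\in H^0(S^*,L^e)$ vanishes on no component of $V$.

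\begin{Lem}\label{Lem:Norm}
If $\nu$ is an order function on $V$, then so is $T_a\nu$.
\end{Lem}
\begin{proof}
Write $\nu=\nu_f$ with $f\in H^0(S^*,L^e)$. Since $\pi_2^*L\simeq\pi_1^*L$ and $S^*$ is normal, we can form
\[
f'=\operatorname{Nm}_{\pi_1}(\pi_2^*f)\in H^0(S^*,L^{e\deg a}).
\]
We have $\pi_1^{-1}(V)=\pi_2^{-1}(V)$, and both maps from this scheme to $V$ are \'etale. So, \'etale locally on $V$, the section $f'$ is a product of $\deg a$ pullbacks of $f$ along \'etale maps. It vanishes on no component, and $\nu_{f'}=T_a\nu_f$ at closed points. At any other point $\xi$, both sides agree with their values at a general closed point of $\overline{\{\xi\}}$.
\end{proof}

\subsection{The Siegel tower}
Take $G=\Sp_{2g}(\mathbb{A}_f^p)$ and let $K$ be the principal congruence subgroup of level $n$. The moduli spaces with symplectic level structures prime to $p$, together with their minimal compactifications, form a Hecke tower with $S=\A$ \cite[Chapter V]{FC}. Central leaves are Hecke-stable. The leaf with Newton slopes $\lambda_1\ge\dots\ge\lambda_{2g}$ has dimension
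\begin{equation}\label{Eq:LeafDimension}
\sum_{i=1}^g(g+1-i)(2\lambda_i-1),
\end{equation}
see \cite{Oort09}. In particular, only the supersingular leaves have dimension zero.

\begin{Thm}[Chai, Chai--Oort, D'Addezio--van Hoften]\label{Thm:HO}
Let $W\subseteq\A$ be a non-empty closed subset that is stable under $\Sp_{2g}(\Q_\ell)$ for one prime $\ell\nmid np$.
\begin{enumerate}
\item $W$ is Hecke-stable.
\item $W$ contains a supersingular point.
\item Every non-supersingular leaf is irreducible, and it is contained in $W$ if it meets $W$.
\end{enumerate}
\end{Thm}
\begin{proof}
Part (1) is \cite[Proposition 4.6]{Chai05}. For (2), see \cite{Chai95} and \cite[\S4]{Chai05}. Irreducibility is proved in \cite{CO}. The rest of (3) is the Hecke orbit theorem \cite{DvH}, which for $\A$ holds also when $p=2$ (see \S1.2 there).

That theorem is stated for $\GSp_{2g}(\mathbb{A}_f^p)$, so we explain how to pass to $\Sp_{2g}$. Let $C$ be the leaf and let $W'$ be the top-dimensional part of $W\cap C$. In the tower for $\GSp_{2g}$, the preimage of $W'$ is stable under the subgroup generated by $\Sp_{2g}(\mathbb{A}_f^p)$ and the level $n$ subgroup. This subgroup is normal. Hence the translate by any $h\in\GSp_{2g}(\mathbb{A}_f^p)$ descends to a subvariety $W'_h$ at level $n$. By the projection formula and unimodularity, all $W'_h$ have the same degree. They are defined over one finite field, so there are only finitely many of them. Their union is $\GSp_{2g}(\mathbb{A}_f^p)$-stable, so $\dim W'=\dim C$ and $W'=C$.
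\end{proof}

\subsection{Matrix coefficients}
Let $H$ be a split, simply connected, almost simple group over $\Z_\ell$, with Weyl group $\Omega$ and sum of positive roots $2\rho$. For a dominant cocharacter $\mu$, Macdonald's volume formula \cite{Macdonald} gives
\begin{equation}\label{Eq:Macdonald}
\ell^{\langle2\rho,\mu\rangle}\le\#\big(H(\Z_\ell)\mu(\ell)H(\Z_\ell)/H(\Z_\ell)\big)\le|\Omega|\,\ell^{\langle2\rho,\mu\rangle}.
\end{equation}

\begin{Thm}[{Oh, \cite[Theorem 1.1]{Oh}}]\label{Thm:Oh}
Suppose that $H$ has rank at least two, and let $\Sigma$ be a set of pairwise strongly orthogonal positive roots. Consider a unitary representation of $H(\Q_\ell)$ with no non-zero invariant vector. For all $H(\Z_\ell)$-fixed unit vectors $v,w$ and all dominant $\mu$,
\[
|\langle\mu(\ell)v,w\rangle|\le\prod_{\alpha\in\Sigma}(\langle\alpha,\mu\rangle+1)\,\ell^{-\langle\alpha,\mu\rangle/2}.
\]
\end{Thm}

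For $\Sp_{2g}$ we take $\Sigma$ to be the set of long positive roots. The bound for the element \eqref{Eq:Cartan} is then $\prod_i(2r_i+1)\ell^{-r_i}$.

\section{A self-intersection inequality}\label{Sec:Inequality}
In this section $V\subseteq\PP^M$ is any smooth locally closed subscheme of pure dimension $d\ge1$ and degree $\Delta$, and $f$ is a form of degree $e\ge1$ that vanishes on no component of $V$. We put $B=9M\Delta^4$.

\subsection{Derivatives of controlled degree}
We write $\partial^{(\alpha)}$ for the Hasse derivatives with respect to a system of \'etale coordinates. They detect orders of vanishing in every characteristic, and $\partial^{(\alpha)}$ lowers the order at a closed point by at most $|\alpha|$.

\begin{Lem}\label{Lem:Derivatives}
Any finite set of points of $V$ lies in an open subset $U\subseteq V\cap\mathbb{A}^M$ with \'etale coordinates $t_1,\dots,t_d$ for which the following holds. For every $\alpha$ there is a polynomial $f_\alpha$ of degree at most $e+8M\Delta^2|\alpha|$ that agrees on $U$ with $\partial^{(\alpha)}f$ up to a unit.
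\end{Lem}
\begin{proof}
By (D1) we can choose affine coordinates $(t,u)=(t_1,\dots,t_d,u_1,\dots,u_{M-d})$ and polynomials $F=(F_1,\dots,F_{M-d})$ of degree at most $\Delta$, vanishing on $V$, such that
\[
Q=\partial F/\partial u
\]
is invertible at the given points. Let $J=\det Q$, which has degree at most $M\Delta$. Let $U$ be the locus $J\ne0$ in $V\cap\mathbb{A}^M$. Then $t$ is a system of \'etale coordinates on $U$.

Introduce variables $\sigma=(\sigma_1,\dots,\sigma_d)$ and $w=(w_1,\dots,w_{M-d})$. Taylor expansion gives
\[
F(t+J^2\sigma,\,u+Jw)=F(t,u)+JQw+J^2R(\sigma,w).
\]
Here every monomial $\sigma^\beta w^\gamma$ of $R$ satisfies $2|\beta|+|\gamma|\ge2$, and its coefficient is a polynomial in $(t,u)$ of degree at most $\Delta+2M\Delta^2$. On $U$, the left side vanishes if and only if
\[
w=-\operatorname{adj}(Q)R(\sigma,w).
\]
The coefficients on the right have degree at most $\kappa=4M\Delta^2$. There is no constant term and no term linear in $w$ alone. So the equation has a unique solution $w(\sigma)=\sum_{|\alpha|\ge1}w_\alpha\sigma^\alpha$, and the $w_\alpha$ are polynomials in $(t,u)$.

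We claim that $\deg w_\alpha\le(2|\alpha|-1)\kappa$. Indeed, by induction the contribution of the monomial $\sigma^\beta w^\gamma$ to $w_\alpha$ has degree at most
\[
\kappa+\big(2(|\alpha|-|\beta|)-|\gamma|\big)\kappa\le(2|\alpha|-1)\kappa .
\]
Thus the coefficient of $\sigma^\alpha$ in $(J^2\sigma,Jw(\sigma))$ has degree at most $2\kappa|\alpha|$. Define $f_\alpha$ by
\[
f(t+J^2\sigma,\,u+Jw(\sigma))=\sum_\alpha f_\alpha\sigma^\alpha .
\]
Then $\deg f_\alpha\le e+2\kappa|\alpha|$, and $f_\alpha=J^{2|\alpha|}\partial^{(\alpha)}f$ on $U$.
\end{proof}

\subsection{The inequality}
The important feature of the next bound is that it does not depend on $e$.

\begin{Prop}\label{Prop:Inequality}
Let $1\le c\le d$ and $\eta\ge0$. If $\nu_f\le\eta$ on $V^{(c-1)}$, then
\[
\sum_{\xi\in V^{(c)}}(\nu_f(\xi)-\eta)_+^c\,\deg\xi\le B^c .
\]
\end{Prop}
\begin{proof}
By \eqref{Eq:Trivial} we may assume that $\eta\le\Delta$. It suffices to bound the sum over finitely many points $\xi_1,\dots,\xi_s\in V^{(c)}$ with $\nu_f(\xi_j)>\eta$. Apply Lemma \ref{Lem:Derivatives} to these points, and put $m=\lfloor\eta e\rfloor$. The polynomials $f_\alpha$ with $|\alpha|\le m$ have degree at most $9M\Delta^3e$.

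Their common zero set $X\subseteq U$ is the locus where $\nu_f>\eta$. It contains no point of codimension $c-1$, so it has codimension at least $c$. Let $h_1,\dots,h_c$ be general linear combinations of these $f_\alpha$. For $i\le c$, no component of $\{h_1=\dots=h_{i-1}=0\}\subseteq U$ is contained in $X$. Hence $\{h_1=\dots=h_c=0\}$ has pure codimension $c$ in $U$.

Cut this set with $d-c$ general hyperplanes. We get a finite subset of $U$ that contains $\deg\xi_j$ points of $\overline{\{\xi_j\}}$ for each $j$, and all these points are distinct. At such a point, each $h_i$ vanishes to order at least
\[
\ord_{\xi_j}f-m\ge e(\nu_f(\xi_j)-\eta).
\]
By (D2),
\[
\sum_je^c(\nu_f(\xi_j)-\eta)^c\deg\xi_j\le(9M\Delta^3e)^c\Delta\le e^cB^c.\qedhere
\]
\end{proof}

\section{Hecke operators on cycles}\label{Sec:Cycles}
We return to a Hecke tower and to $V\subseteq S$ as in Section \ref{Sec:Towers}.

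\subsection{A unitary representation}
Give each point $\xi\in V^{(c)}$ the mass $\deg\xi$, and write $\|\cdot\|_q$ for the resulting $L^q$-norms. Since every mass is at least one,
\begin{equation}\label{Eq:Norms}
\|\phi\|_\infty\le\|\phi\|_{q'}\le\|\phi\|_q\qquad(q\le q').
\end{equation}
Let $\mathcal{H}_c=L^2(V^{(c)})$. Define an operator $\Pi$ as follows. On a finite Hecke orbit in $V^{(c)}$, the function $\Pi\phi$ is the weighted mean of $\phi$ over that orbit. On an infinite orbit it is zero.

\begin{Lem}\label{Lem:Unitary}
There is a unitary representation $\widetilde{\mathcal{H}}_c$ of $G$ whose space of $K$-fixed vectors is $\mathcal{H}_c$, such that $\langle T_a\phi,\psi\rangle=\langle a\phi,\psi\rangle$ for $\phi,\psi\in\mathcal{H}_c$. The operator $\Pi$ is the orthogonal projection from $\mathcal{H}_c$ onto the $G$-fixed vectors.
\end{Lem}
\begin{proof}
For $K'\subseteq K$ open, let $V_{K'}\subseteq S_{K'}$ be the preimage of $V$. Give $\xi\in V_{K'}^{(c)}$ the mass $\deg_L(\xi)/[K:K']$, where the degree is computed in $S_{K'}^*$. Let $\mathcal{H}_c(K')$ be the corresponding $L^2$-space.

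If $K''\subseteq K'$, then the degrees of the points of $V_{K''}$ above $\xi$ have sum $[K':K'']\deg_L(\xi)$, by the projection formula. So pullback $\mathcal{H}_c(K')\to\mathcal{H}_c(K'')$ is an isometric embedding. If $K'$ and $a^{-1}K'a$ both lie in $K$, they have the same index because $G$ is unimodular. The isomorphism $a\colon V_{K'}\to V_{a^{-1}K'a}$ preserves degrees, so it preserves masses.

Thus $G$ acts by isometries, with open stabilisers, on $\bigcup_{K'}\mathcal{H}_c(K')$. Let $\widetilde{\mathcal{H}}_c$ be the completion. Averaging over $K$ maps each $\mathcal{H}_c(K')$ onto $\mathcal{H}_c$, and it maps $a\phi$ to $T_a\phi$ for $\phi\in\mathcal{H}_c$. This proves the first assertion. A vector of $\mathcal{H}_c$ is $G$-fixed exactly when it is constant on Hecke orbits. Being square-summable, it then vanishes on the infinite orbits.
\end{proof}

For $a\in G$ and $1\le c\le d$, put
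\[
\theta(a)=\max_{1\le c\le d}\|T_a-\Pi\|_{\mathcal{H}_c},\qquad
\sigma_c=\inf_O\sum_{\xi\in O}\deg\xi,\qquad q_c=\max(c,2).
\]
Here $O$ runs over the finite Hecke orbits in $V^{(c)}$, and $\sigma_c=\infty$ if there are none. The closure of such an $O$ is Hecke-stable of pure codimension $c$, and its degree is $\sum_{\xi\in O}\deg\xi$.

\subsection{Decay of order functions}
\begin{Thm}\label{Thm:Decay}
Let $\nu$ be an order function on $V$, let $a_1,\dots,a_d\in G$, and put $B=9M(\deg V)^4$. For every closed point $x\in V$,
\[
(T_{a_d}\cdots T_{a_1}\nu)(x)\le B\sum_{c=1}^d\Big(\sigma_c^{-1/c}+2\,\theta(a_c)^{2/q_c}\Big).
\]
\end{Thm}
\begin{proof}
Put $\nu_0=\nu$ and $\nu_c=T_{a_c}\nu_{c-1}$. These are order functions by Lemma \ref{Lem:Norm}. Let $\eta_c$ be the supremum of $\nu_c$ on $V^{(c)}$. Then $\eta_0=0$, and we have to bound $\eta_d$.

Fix $c\ge1$ and let $\phi=(\nu_{c-1}-\eta_{c-1})_+$, regarded as a function on $V^{(c)}$. Proposition \ref{Prop:Inequality} says that $\|\phi\|_c\le B$. The operator $T_{a_c}$ is an average over points of the same codimension. Therefore, on $V^{(c)}$,
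\[
\nu_c\le\eta_{c-1}+\Pi\phi+(T_{a_c}-\Pi)\phi .
\]
H\"older's inequality on each finite orbit gives $\|\Pi\phi\|_\infty\le\sigma_c^{-1/c}B$.

The operator $T_{a_c}-\Pi$ has norm at most $\theta(a_c)$ on $L^2$ and at most $2$ on $L^\infty$. By the Riesz--Thorin theorem and \eqref{Eq:Norms},
\[
\|(T_{a_c}-\Pi)\phi\|_\infty\le\|(T_{a_c}-\Pi)\phi\|_{q_c}\le2\,\theta(a_c)^{2/q_c}\|\phi\|_{q_c}\le2\,\theta(a_c)^{2/q_c}B .
\]
So $\eta_c\le\eta_{c-1}+B(\sigma_c^{-1/c}+2\theta(a_c)^{2/q_c})$, and we sum over $c$.
\end{proof}

\subsection{The spectral gap in the Siegel case}
\begin{Prop}\label{Prop:Gap}
For the Siegel tower, for every $V\subseteq\A$ as above and every $a\in\Sp_{2g}(\mathbb{A}_f^{np})$,
\[
\theta(a)\ll_{g,\varepsilon}N(a)^{\varepsilon-1}.
\]
\end{Prop}
\begin{proof}
Let $\ell\nmid np$ and write $K=\Sp_{2g}(\Z_\ell)\times K^\ell$. The group $\Sp_{2g}(\Q_\ell)$ acts on the $K^\ell$-fixed vectors of $\widetilde{\mathcal{H}}_c$. Its invariant vectors there are the functions in $\mathcal{H}_c$ that are constant on $\Sp_{2g}(\Q_\ell)$-orbits, and these are supported on the finite orbits.

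Let $O$ be such a finite orbit. Its closure in $\A$ is Hecke-stable by Theorem \ref{Thm:HO}(1). Hence so is $O$, which is the set of generic points of that closure. Thus the invariant vectors of $\Sp_{2g}(\Q_\ell)$ are exactly the $G$-fixed vectors. Applying Theorem \ref{Thm:Oh} to their orthogonal complement gives
\[
\|T_{a_\ell}-\Pi\|\le\prod_{i=1}^g(2r_i+1)\ell^{-r_i}.
\]
We may assume that $N=N(a)>1$. Since $T_{a_\ell}\Pi=\Pi T_{a_\ell}=\Pi$, we have $T_a-\Pi=\prod_{\ell\mid N}(T_{a_\ell}-\Pi)$. So $\theta(a)\le\tau(N^2)^g/N$, where $\tau$ is the divisor function.
\end{proof}

\section{Degrees of Hecke-stable subvarieties}\label{Sec:Degrees}
In this section we prove Theorem \ref{Thm:III}. Implied constants depend only on $g$ and $n$.

\subsection{The flag space}
Fix a smooth projective toroidal compactification of the moduli space over $\Z[1/n,\zeta_n]$ \cite{FC}. Let $\E\subseteq\mathbb{H}$ be the canonical extensions of the Hodge bundle and of the first de Rham cohomology. Let $\Fl^{\tor}$ be the bundle of complete flags $0\subset\E_1\subset\dots\subset\E_g=\E$, and put $L_i=\E_i/\E_{i-1}$.

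Choose a very ample line bundle $\mathcal{L}$ on $\Fl^{\tor}$ over $\Z[1/n,\zeta_n]$ such that $\mathcal{L}\otimes L^{-1}$ and all $\mathcal{L}\otimes L_i^{\pm1}$ are very ample. We write $\deg_{\mathcal{L}}$ for degrees with respect to it.

We now pass to the fibre over $\fpbar$, and let $\Fl\subseteq\Fl^{\tor}$ be the part above $\A$. It has dimension $g^2$. Prime-to-$p$ isogenies induce isomorphisms on de Rham cohomology. So the Hecke correspondences lift to finite \'etale correspondences of $\Fl$, and we can speak of Hecke-stable subsets of $\Fl$.

The conjugate filtration is an exact sequence
\[
0\to(\mathbb{H}/\E)^{(p)}\to\mathbb{H}\to\E^{(p)}\to0 ,
\]
which extends over the toroidal boundary; see \cite{EvdG} or \cite[\S6]{GK}. We have $\mathbb{H}/\E\simeq\E^\vee$, so the flag $\E_\bullet$ induces flags on both outer terms. We obtain a complete flag $\mathbb{D}_\bullet$ of $\mathbb{H}$ over $\Fl^{\tor}$ whose graded pieces are the bundles $L_i^{\pm p}$. For $y\in\Fl^{\tor}$ and $1\le i\le g$, put
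\[
\Sigma_i(y)=\{\,j:\ \E_{i,y}\cap\mathbb{D}_{j,y}\ne\E_{i,y}\cap\mathbb{D}_{j-1,y}\,\}\subseteq\{1,\dots,2g\}.
\]
We call $w(y)=(\Sigma_1(y),\dots,\Sigma_g(y))$ the \emph{position} of $y$. It is constant on Hecke orbits in $\Fl$.

The sections in the next lemma are those of the Pieri formula in \cite{EvdG}; compare the Hasse invariants of \cite{GK}. Part (2) is the argument of Raynaud used in \cite{Oort01}. What matters for us is that the weight is linear in $p$.

\begin{Lem}\label{Lem:Section}
Let $Y\subseteq\Fl$ be closed and irreducible, with closure $\overline Y\subseteq\Fl^{\tor}$.
\begin{enumerate}
\item There are integers $b_j$ with $\sum_j|b_j|\le D(p+1)$, and a section of $\bigotimes_jL_j^{b_j}$ over $\overline Y$, that vanishes exactly where the position differs from the generic position on $Y$.
\item If the position is constant on $Y$, then every complete subvariety of $Y$ is finite.
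\end{enumerate}
\end{Lem}
\begin{proof}
Order the $i$-element subsets $\Sigma\subseteq\{1,\dots,2g\}$ by the value of $\sum_{j\in\Sigma}2^j$. Choose a local basis $e_j$ of $\mathbb{H}$ adapted to $\mathbb{D}_\bullet$, and let $\operatorname{Fil}_\Sigma\subseteq\bigwedge^i\mathbb{H}$ be spanned by the wedge products $e_{\Sigma'}$ with $\Sigma'\le\Sigma$. This does not depend on the basis. The graded piece of index $\Sigma$ is $\bigotimes_{j\in\Sigma}\gr_j\mathbb{D}$. Reducing to echelon form shows that $\Sigma_i(y)$ is the least $\Sigma$ with $\det\E_{i,y}\subseteq\operatorname{Fil}_{\Sigma,y}$.

Let $(\Sigma_1,\dots,\Sigma_g)$ be the generic position on $Y$. The inclusion $\det\E_i\subseteq\operatorname{Fil}_{\Sigma_i}$ holds generically, so it holds on the whole integral scheme $\overline Y$. We get maps
\[
s_i\colon\det\E_i\to\bigotimes_{j\in\Sigma_i}\gr_j\mathbb{D}\qquad(1\le i\le g),
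\]
and $s_i(y)\ne0$ exactly when $\Sigma_i(y)=\Sigma_i$. Their product is the section required in (1), since $\sum_{i\le g}i(p+1)=D(p+1)$.

In case (2), all $s_i$ are isomorphisms over $Y$. The subgroup of $\operatorname{Pic}(Y)$ generated by the $L_j$ is also generated by the $\det\E_i$. It is therefore finitely generated and $p$-divisible, and hence finite. Since $\omega=\bigotimes_jL_j$ is ample on $\A$, some product of powers of the $L_j$ is ample on $\Fl$. So $Y$ carries an ample line bundle of finite order, which proves (2).
\end{proof}

\subsection{Cutting down a Hecke-stable subset}
\begin{Lem}\label{Lem:NonConstant}
Let $Y\subseteq\Fl$ be closed and Hecke-stable. The position is not constant on any irreducible component $Y_0$ of $Y$ of positive dimension.
\end{Lem}
\begin{proof}
Let $Y'$ be the closure of the Hecke orbit of the generic point of $Y_0$. It is a Hecke-stable union of components of $Y$, all of dimension $\dim Y_0$. Every point of $Y'$ is a Hecke translate of a point of $Y_0$, because the correspondences are finite. The image $W'\subseteq\A$ of $Y'$ is closed and Hecke-stable. By Theorem \ref{Thm:HO}(2) it contains a supersingular point, and hence so does $Y_0$.

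Suppose that the position is constant on $Y_0$, and let $r$ be the generic $p$-rank on $Y_0$. By \cite{Oort74}, the $p$-rank drops purely in codimension one, and the locus of $p$-rank zero in $\A$ is complete. So $Y_0$ contains a non-empty complete subvariety of dimension at least $\dim Y_0-r$. Lemma \ref{Lem:Section}(2) gives $1\le\dim Y_0\le r$.

By Theorem \ref{Thm:HO}(3), the set $W'$ then contains a leaf of $p$-rank $r$. By \eqref{Eq:LeafDimension} and since $g\ge2$, this leaf has dimension at least $\sum_{i\le r}(g+1-i)>r$. This contradicts $\dim W'\le\dim Y_0\le r$.
\end{proof}

\begin{Prop}\label{Prop:Cut}
Let $Y\subseteq\Fl$ be a non-empty closed Hecke-stable subset of pure dimension $m\ge1$. Then $Y$ contains a non-empty closed Hecke-stable subset $Y^-$ of pure dimension $m-1$ with
\[
\deg_{\mathcal{L}}Y^-\le D(p+1)\deg_{\mathcal{L}}Y .
\]
\end{Prop}
\begin{proof}
Let $Y^-$ be the set of $y\in Y$ that lie on a component whose generic position differs from $w(y)$. It is Hecke-stable, since the correspondences are finite \'etale and preserve positions. It is non-empty by Lemma \ref{Lem:NonConstant}.

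The contribution of a component $Y_0$ is the zero set in $Y_0$ of the section in Lemma \ref{Lem:Section}(1). So it has pure dimension $m-1$, and its degree is at most
\[
\sum_jb_j\,\big(L_j\cdot\mathcal{L}^{m-1}\cdot\overline{Y_0}\big)\le\sum_j|b_j|\,\deg_{\mathcal{L}}Y_0 .
\]
The inequality holds because the bundles $\mathcal{L}\otimes L_j^{\pm1}$ are ample.
\end{proof}

\subsection{Finite orbits}
\begin{Prop}\label{Prop:Finite}
A non-empty finite Hecke-stable subset of $\Fl(\fpbar)$ has $\gg p^{g^2}$ elements.
\end{Prop}
\begin{proof}
By Theorem \ref{Thm:HO}(2), the set contains a point $y$ whose abelian variety $A$ is supersingular. Let $\dagger$ be the Rosati involution of $\operatorname{End}^0(A)$, and let $I$ be the $\Q$-group defined by $\gamma^\dagger\gamma=1$. It is an inner form of $\Sp_{2g}$ that is compact at infinity, and $I(\mathbb{A}_f^p)\simeq G$. Let $U\subseteq I(\Q_p)$ be the compact open subgroup of automorphisms of the polarised $p$-divisible group of $A$ that preserve the flag.

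The Hecke orbit of $y$ is $(I(\Q)\cap U)\backslash G/K$. By weak approximation this is $I(\Q)\backslash I(\mathbb{A}_f)/UK$. So its cardinality is at least
\begin{equation}\label{Eq:Mass}
\vol\big(I(\Q)\backslash I(\mathbb{A}_f)\big)/\vol(UK).
\end{equation}

\textbf{Step 1.} There is a quasi-isogeny, compatible with polarisations, from $A$ to a principally polarised superspecial abelian variety. Let $U_0\subseteq I(\Q_p)$ be the automorphism group of the polarised $p$-divisible group of the latter. The mass formula \cite{HI,Ekedahl} gives
\[
\vol\big(I(\Q)\backslash I(\mathbb{A}_f)\big)/\vol(U_0K)\gg\prod_{i=1}^g\big(p^i+(-1)^i\big).
\]
The group $U_0$ is a parahoric subgroup whose reductive quotient is the unitary group in $g$ variables over $\mathbb{F}_p$. So a Sylow pro-$p$ subgroup $U_1\subseteq U_0$ has index $\prod_{i=1}^g(p^i-(-1)^i)$. Hence
\begin{equation}\label{Eq:Iwahori}
\vol\big(I(\Q)\backslash I(\mathbb{A}_f)\big)/\vol(U_1K)\gg\prod_{i=1}^g(p^{2i}-1)\gg p^{g^2+g}.
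\end{equation}
Since $I$ is simply connected, every compact subgroup of $I(\Q_p)$ lies in a parahoric subgroup. The Sylow pro-$p$ subgroups of parahoric subgroups are the pro-$p$ Iwahori subgroups, and these are all conjugate \cite{Tits}. So every pro-$p$ subgroup of $I(\Q_p)$ has volume at most $\vol(U_1)$.

\textbf{Step 2.} Let $U^+$ be the kernel of the action of $U$ on the lines $L_{1,y},\dots,L_{g,y}$. It acts unipotently on $\E_y$ and on $\mathbb{H}_y/\E_y\simeq\E_y^\vee$. Thus it acts unipotently on the Dieudonn\'e module of $A$ modulo $p$, and so it is a pro-$p$ group. The quotient $U/U^+$ is finite abelian of order prime to $p$. By the Schur--Zassenhaus theorem it lifts to a subgroup $\Lambda\subseteq U$. We claim that $|\Lambda|\le(p+1)^g$.

The algebra $\operatorname{End}^0(A)\otimes\Q_p$ is central simple of degree $2g$. The subalgebra generated by $\Lambda$ is a product of unramified extensions of $\Q_p$, so it has dimension at most $2g$. It is stable under $\dagger$. In each minimal $\dagger$-stable factor, we count the elements $\gamma$ of finite order prime to $p$ with $\gamma^\dagger\gamma=1$.
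\begin{itemize}
\item If the factor consists of two fields of degree $s$ exchanged by $\dagger$, there are $p^s-1$.
\item If it is a field of degree $2s$ on which $\dagger$ is non-trivial, there are $p^s+1$.
\item If it is a field on which $\dagger$ is trivial, there are two for odd $p$ and one for $p=2$.
\end{itemize}
In each case a factor of dimension $t$ contributes at most $(p+1)^{t/2}$. This proves the claim.

It follows that $\vol(U)\le(p+1)^g\vol(U_1)$. By \eqref{Eq:Iwahori}, the quantity \eqref{Eq:Mass} is $\gg p^{g^2}$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:III}}
By Theorem \ref{Thm:HO}(1), the set $W$ is Hecke-stable. Its preimage $Y\subseteq\Fl$ is closed, Hecke-stable and of pure dimension $g^2-c$.

The bundles $L$ and $\mathcal{L}\otimes L^{-1}$ embed $\Fl^{\tor}$ in a product $\PP^M\times\PP^{M'}$, with $M'$ independent of $p$. The Segre embedding of this product corresponds to $\mathcal{L}$. The components of $\overline Y$ are components of $\Fl^{\tor}\cap(\overline W\times\PP^{M'})$, and $\overline W\times\PP^{M'}$ has degree at most $2^{D+M'}\deg W$. So (D3) gives $\deg_{\mathcal{L}}Y\ll\deg W$.

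Apply Proposition \ref{Prop:Cut} exactly $g^2-c$ times. We obtain a non-empty finite Hecke-stable set with $\ll p^{g^2-c}\deg W$ elements. By Proposition \ref{Prop:Finite} it has $\gg p^{g^2}$ elements. Hence $\deg W\gg p^c$. \qed

\section{Proof of the main theorems and some variants}\label{Sec:Proofs}

\subsection{Factoring a Hecke operator}
If $a=a_d\cdots a_1$ in $G$, then $KaK\subseteq Ka_dK\cdots Ka_1K$. So for every function $\phi\ge0$,
\begin{equation}\label{Eq:Domination}
T_a\phi\le\frac{\deg a_1\cdots\deg a_d}{\deg a}\;T_{a_d}\cdots T_{a_1}\phi .
\end{equation}

\begin{Lem}\label{Lem:Factor}
Let $1\le d\le D$. Let $a\in\Sp_{2g}(\mathbb{A}_f^{np})$ have all its components of the form \eqref{Eq:Cartan}, and suppose that $R=(N/P^{gd})^{\delta_d}>1$. Then there is a factorisation $a=a_d\cdots a_1$ with
\[
R^{q_c/2}\le N(a_c)\le N\quad(1\le c\le d),\qquad\deg a_1\cdots\deg a_d\ll_g\deg a .
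\]
\end{Lem}
\begin{proof}
Each $a_\ell$ is a product of elements \eqref{Eq:Cartan} with $(r_1,\dots,r_g)=(1,\dots,1,0,\dots,0)$. Each of these has level at most $P^g$, and levels multiply. List all these factors in increasing order of the prime.

For $c=1,\dots,d-1$, let $a_c$ be the product of the shortest initial segment of the remaining list that has level at least $R^{q_c/2}$. Its level is at most $P^gR^{q_c/2}$. Since $\sum_{c=1}^dq_c/2=1/\delta_d$, we have
\[
N=\prod_{c=1}^dP^gR^{q_c/2}.
\]
So the list does not run out, and the product $a_d$ of the remaining factors has level at least $R^{q_d/2}$.

The ratio $\deg a_1\cdots\deg a_d/\deg a$ is a product over primes. A prime that occurs in only one segment contributes $1$. By \eqref{Eq:Macdonald}, any other prime contributes at most $|\Omega|^d$. There are at most $d-1$ such primes.
\end{proof}

\subsection{Proof of Theorems \ref{Thm:I} and \ref{Thm:II}}
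\begin{Thm}\label{Thm:Orders}
Let $V$ be either a central leaf of dimension $d\ge1$, or $\A$ itself with $d=D$. Put $\beta=0$ in the first case and $\beta=1/p$ in the second. For every order function $\nu$ on $V$, every $x\in V(\fpbar)$ and every $a\in\Sp_{2g}(\mathbb{A}_f^{np})$,
\[
(T_a\nu)(x)\ll_{g,n,\varepsilon}(\deg V)^4\bigg(\beta+N^\varepsilon\Big(\frac{P^{gd}}{N}\Big)^{\delta_d}\bigg).
\]
\end{Thm}
\begin{proof}
The operator $T_a$ depends only on the double coset, so we may take $a$ in the form \eqref{Eq:Cartan}. Let $R=(N/P^{gd})^{\delta_d}$. If $R\le1$, the bound follows from \eqref{Eq:Trivial}. Otherwise we factor $a$ by Lemma \ref{Lem:Factor}. Then \eqref{Eq:Domination} and Theorem \ref{Thm:Decay} give
\[
(T_a\nu)(x)\ll(\deg V)^4\sum_{c=1}^d\big(\sigma_c^{-1/c}+\theta(a_c)^{2/q_c}\big).
\]
By Proposition \ref{Prop:Gap}, we have $\theta(a_c)^{2/q_c}\ll N^\varepsilon R^{-1}$. If $V$ is a leaf, then $\sigma_c=\infty$ for all $c\ge1$ by Theorem \ref{Thm:HO}(3). If $V=\A$, then $\sigma_c^{-1/c}\ll1/p$ by Theorem \ref{Thm:III}.
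\end{proof}

\begin{proof}[Proof of Theorems \ref{Thm:I} and \ref{Thm:II}]
Let $V=C$ or $V=\A$; both are irreducible. We may assume that $Z$ is non-empty. Choose a point of $V\setminus Z$. Applying (D1) to each component of $\overline Z$ and multiplying, we find a form $f$ of degree $\deg Z$ that vanishes on $Z$ but not at this point. Then $1_Z\le\deg Z\cdot\nu_f$, and Theorem \ref{Thm:Orders} applies.
\end{proof}

\begin{Rem}
Let $a=\operatorname{diag}(m,\dots,m,m^{-1},\dots,m^{-1})$ with $m=m_1\cdots m_d$ and the $m_c$ pairwise coprime. Then $T_a$ factors exactly, and Theorem \ref{Thm:Decay} gives decay as soon as all $m_c$ are large. Almost all integers have $d$ distinct prime factors above any given bound. So the proportion in Theorem \ref{Thm:I} tends to zero, uniformly in $x$, along a set of $m$ of density one among the integers prime to $np$.
\end{Rem}

\subsection{Consequences}\label{Sec:Consequences}
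The first consequence is a Sturm bound in which the cusp is replaced by one abelian variety.

\begin{Cor}
Fix a prime $\ell\nmid n$ and a real number $\kappa>(D^2+D+2)/4$. There is a constant $c_0=c_0(g,n,\ell,\kappa)$ with the following property for all $p\nmid n\ell$. Let $f\in H^0(\A,\omega^k)$ with $k\ge1$, and let $a\in\Sp_{2g}(\Q_\ell)$ have level at least $c_0k^\kappa$. Let $x\in\A(\fpbar)$, and suppose that $x$ is ordinary or that $p\ge c_0k$. If $f$ vanishes at half or more of the points of $T_a(x)$, then $f=0$.
\end{Cor}
\begin{proof}
Suppose that $f\ne0$. By the Koecher principle, a power of $f$ is a section of $L^k$ on the minimal compactification. Its order function is at least $1/k$ at each zero of $f$. So the left side in Theorem \ref{Thm:Orders} is at least $1/(2k)$. For large $c_0$ this contradicts that theorem, applied to the ordinary locus in the first case and to $\A$ in the second.
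\end{proof}

\begin{Cor}
Let $O\subseteq\A(\fpbar)$ be the Hecke orbit of any supersingular point, and let $Z\subsetneq\A$ be closed. Then
\[
\#(O\cap Z)\ll_{g,n}\frac{\deg Z}{p}\,\#O .
\]
In particular, for $g\ge4$ the proportion of Jacobians in $O$ is $O_{g,n}(1/p)$.
\end{Cor}
\begin{proof}
Closed points have mass one, and $\Pi T_a=\Pi$. So the mean of $T_a1_Z$ over $O$ is $\#(O\cap Z)/\#O$. Apply Theorem \ref{Thm:II} and let $N$ tend to infinity through powers of one prime. For $g\ge4$, the closure of the Torelli locus is a closed subscheme over $\Z[1/n,\zeta_n]$ whose fibres have dimension $3g-3<D$ and bounded degree.
\end{proof}

The next statement bounds the level of an isogeny that carries a given family into a given subvariety. For isogenies supported on a fixed finite set of primes, it makes the Andr\'e--Pink--Zannier theorem of \cite{LS} for $\A$ quantitative, and it holds on every leaf.

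\begin{Cor}
Let $Z\subsetneq C$ and $a$ be as in Theorem \ref{Thm:I}. Let $\xi$ be a point of the scheme $C$. Suppose that the image of the absolute Galois group of its residue field has finite index $\iota$ in $\prod_{\ell\mid N}\Sp_{2g}(\Z_\ell)$. If one Hecke neighbour of $\xi$ of type $a$ lies in $Z$, then
\[
N^{\delta_d-\varepsilon}\ll_{g,n,\varepsilon}\iota\,P^{gd\delta_d}(\deg C)^4\deg Z .
\]
\end{Cor}
\begin{proof}
Every Galois orbit in $KaK/K$ has at least $(\deg a)/\iota$ elements, so $(T_a1_Z)(\xi)\ge1/\iota$. As $Z$ is closed, the same bound holds at every closed point of $C$ in the closure of $\xi$. Now apply Theorem \ref{Thm:I}.
\end{proof}

\subsection{Proper Shimura varieties of Hodge type}
Let $(\mathsf{G},\mathsf{X})$ be a Shimura datum of Hodge type, let $p>2$, and let $\ell\ne p$ be prime. Take a level $U=U_pU_\ell U^{p\ell}$ with $U_p$ and $U_\ell$ hyperspecial and $U^{p\ell}$ sufficiently small. Let $\operatorname{Sh}$ be the geometric special fibre of the canonical integral model. Measure degrees with a very ample power of the Hodge line bundle.

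Assume that $\operatorname{Sh}$ is proper, that $\mathsf{G}_{\Q_\ell}$ is split, and that the almost simple factors $H_1,\dots,H_s$ of $\mathsf{G}^{\mathrm{sc}}_{\Q_\ell}$ all have rank at least two. Let $\mu$ be a regular dominant cocharacter of the $\Z_\ell$-model of $\mathsf{G}^{\mathrm{sc}}$ determined by $U_\ell$.

\begin{Thm}\label{Thm:Hodge}
Let $C\subseteq\operatorname{Sh}$ be a central leaf in a $\Q$-non-basic Newton stratum, in the sense of \cite[\S8.3]{DvH}. There are constants $c_0,\delta>0$ such that
\[
(T_{\mu(\ell^r)}1_Z)(x)\le c_0\,\deg Z\cdot\ell^{-\delta r}
\]
for all nowhere dense closed $Z\subseteq C$, all $x\in C(\fpbar)$ and all $r\ge0$.
\end{Thm}
\begin{proof}
Varying the level at $\ell$ gives a Hecke tower for $G=\mathsf{G}(\Q_\ell)$ and $K=U_\ell$. The leaf $C$ is smooth and equidimensional, say of dimension $d$. By \cite[\S8.6]{DvH}, every closed $G$-stable subset of $C$ is a union of connected components. So $\sigma_c=\infty$ and $\Pi=0$ for $c\ge1$.

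The centre of $G$ acts on $\operatorname{Sh}$ through a finite group. Together with the image of $\mathsf{G}^{\mathrm{sc}}(\Q_\ell)$, it generates a normal subgroup of finite index in $G$. Hence $C^{(c)}$ contains no finite $\mathsf{G}^{\mathrm{sc}}(\Q_\ell)$-orbit either. If $\Pi_i$ is the projection of $\mathcal{H}_c$ onto the $H_i(\Q_\ell)$-fixed vectors, this says that $\Pi_1\cdots\Pi_s=0$.

Write $\mu=(\mu_1,\dots,\mu_s)$. Then $T_{\mu(\ell^r)}$ is the product of the contractions $T_{\mu_i(\ell^r)}$, and Theorem \ref{Thm:Oh} gives
\[
\theta(\mu(\ell^r))\le\max_c\sum_{i=1}^s\|T_{\mu_i(\ell^r)}-\Pi_i\|_{\mathcal{H}_c}\ll\ell^{-r/3}.
\]
Write $r=r_1+\dots+r_d$ with all $r_c\ge\lfloor r/d\rfloor$. By (D1) there is a form $f$ of degree $\deg Z$ that vanishes on $Z$ and on no component of $C$. Apply \eqref{Eq:Macdonald}, \eqref{Eq:Domination} and Theorem \ref{Thm:Decay} to $\nu_f$ with $a_c=\mu(\ell^{r_c})$.
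\end{proof}

\subsection{Further questions}
\begin{Question}
Does Theorem \ref{Thm:I} hold without the factor $P^{gd}$, perhaps with a smaller exponent?
\end{Question}

Our argument spends one Hecke operator on each codimension, so it cannot handle an operator that does not factor.

\begin{Question}
Does Theorem \ref{Thm:III} hold for all Shimura varieties of Hodge type?
\end{Question}

The flag space and its sections exist in that generality \cite{GK}. One would also need analogues of Lemma \ref{Lem:NonConstant} and Proposition \ref{Prop:Finite}.

\end{document}
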